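\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ee}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ssum}{\sideset{}{^{*}}\sum}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Sums of Two Squares and Three Cubes of Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Linnik proved that every large integer is a sum of two squares and three cubes, and Hooley established the corresponding asymptotic formula. In this paper we extend both results to cubes of primes. We obtain the expected asymptotic formula for the equation $N=x^2+y^2+p_1^3+p_2^3+p_3^3$, for every large $N$ and with no congruence condition. We also show that $x$ and $y$ may be taken to have a bounded number of prime factors.

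The proof rests on two estimates. The first is a large value estimate for cubic Weyl sums with arbitrary coefficients, which gives sums of three cubes of primes the level of distribution $1/2$. The second is a power-saving asymptotic formula for a binary quadratic form plus three cubes, proved by Jutila's circle method with factorable moduli. It allows us to apply a sieve in the range of divisors that the first estimate does not reach.
\end{abstract}

\maketitle

\section{Introduction}

Waring's problem with mixed powers concerns the equation
\[
N=x_1^{k_1}+\dots+x_s^{k_s},
\]
and the Waring--Goldbach problem asks for its solutions in primes. The difficulty is governed by the sum $k_1^{-1}+\dots+k_s^{-1}$. When this sum is at most $2$, even square-root cancellation in every generating function does not make the minor arcs smaller than the main term. This is the convexity barrier of the circle method, and it has been overcome for few equations; see \cite{Woo} for a discussion.

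Lagrange's equation $N=x_1^2+\dots+x_4^2$ lies exactly on the barrier. For large $N\equiv4\bmod{24}$, Sun \cite{Sun} recently solved it in two primes and two almost-primes, and Green and Peluse \cite{GP} solved it in four primes.

Another classical equation on the barrier is
\begin{equation}\label{eq:main}
N=x^2+y^2+x_1^3+x_2^3+x_3^3 .
\end{equation}
Linnik \cite{Lin} proved that it is soluble in non-negative integers for all large $N$, and Hooley \cite{Ho81} found the asymptotic formula for the number of solutions. One expects a solution in five primes whenever $N$ is large and odd. The known results with prime cubes require more summands or allow exceptions. For example, Li and Zhang \cite{LZ} showed that every large even integer is a sum of five cubes of primes and the square of a number with at most six prime factors. Zhang, Bai and Li \cite{ZBL} showed that all but $O(X^{1/12+\ee})$ even integers up to $X$ are sums of two squares and four cubes of primes. The argument of \cite{GP} does not carry over to \eqref{eq:main}. It uses a nearly sharp second moment bound for the number of representations by two squares, and no such bound is known for three cubes.

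To our knowledge, the solubility of \eqref{eq:main} for all large $N$ with $x_1,x_2,x_3$ prime has remained open, even when $x$ and $y$ are unrestricted. Our first theorem settles this problem, with an asymptotic formula. Put
\[
R(N)=\sum_{\substack{x^2+y^2+p_1^3+p_2^3+p_3^3=N\\ x,y\in\Z}}\log p_1\log p_2\log p_3 .
\]
Let $\chi$ be the non-principal character modulo $4$, and define
\[
S^*(q,a)=\ssum_{x\bmod q}e\Big(\frac{ax^3}{q}\Big),\qquad
\mathfrak s(q)=\ssum_{a\bmod q}\Big(\frac{S^*(q,a)}{\varphi(q)}\Big)^3e\Big(-\frac{aN}{q}\Big).
\]

\begin{theo}\label{T1}
For $N\ge2$, we have
\[
R(N)=\pi\,\Gamma(4/3)^3\,\mathfrak S(N)N+O\Big(\frac{N}{(\log N)^{1/20}}\Big),
\qquad \mathfrak S(N)=\sum_{q=1}^\infty\frac{\chi(q)\mathfrak s(q)}{q},
\]
and $1\ll\mathfrak S(N)\ll1$. In particular, every sufficiently large integer is a sum of two squares and three cubes of primes.
\end{theo}

We can also restrict the two squares. Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity.

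\begin{theo}\label{T2}
There is an absolute constant $r$ such that every sufficiently large integer $N$ can be written as
\[
N=x^2+y^2+p_1^3+p_2^3+p_3^3,
\]
where $p_1,p_2,p_3$ are primes and $x,y$ are positive integers with $\Omega(xy)\le r$.
\end{theo}

Our method does not make $x$ or $y$ prime, so the conjecture with five primes remains open. We have not computed $r$. Both theorems are unconditional, but they are ineffective because we use the Siegel--Walfisz theorem.

We now describe the proofs. The number of representations of $m$ as a sum of two squares is $r(m)=4\sum_{uv=m}\chi(u)$. As in Hooley's work \cite{Ho57} on a prime and two squares, we treat separately the terms in which $u$ and $v$ are far apart and those in which they are close together.

For the first kind we need a Bombieri--Vinogradov theorem for $m=N-p_1^3-p_2^3-p_3^3$, with moduli nearly as large as $N^{1/2}$ (Proposition \ref{prop:BV}). For moduli beyond $N^{1/3}$, the second and fourth moments of the cubic Weyl sum miss this by a power of $\log N$. We gain more than any such power by showing that large values carry very little of the fourth moment (Lemma \ref{lem:tail}). The reason is that cubes lie in few residue classes modulo a product of many primes $\ell\equiv1\bmod3$, while their differences are almost all distinct. The same principle underlies the combinatorial large sieve of Croot, Mao, Pohoata, Sheffer and Yip \cite{CMPSY} for Sidon sets.

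For the second kind we replace the primes by a sieve majorant and exploit the oscillation of $\chi$, again following \cite{Ho57}. This requires counting the solutions of $kuv+x_1^3+x_2^3+x_3^3=N$ in residue classes with a power saving (Proposition \ref{prop:count}). Kloosterman's refinement alone stops just short of such a saving. We use it on wide major arcs, and apply Jutila's circle method on the minor arcs. The two methods were combined by Blomer and Li \cite{BL} for shifted convolution sums with the divisor function. Hu and L\"u \cite{HL} extended this to binary quadratic forms, using the fact that on the Jutila moduli the binary Gauss sum does not depend on the numerator. We use the same fact. We also observe that at Jutila's fractions $a/q$ the indicator function of the minor arcs has a Fourier expansion in $\bar a/q$ with small $\ell^1$ norm. The saving then comes from the $q$-analogue of van der Corput's method, in the form due to Graham and Ringrose \cite{GR}; compare Heath-Brown \cite{HB} for a single cubic Weyl sum.

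For Theorem \ref{T2} we make $m$ divisible by a product of many primes that split in $\Z[i]$. One solution then produces many pairs $(x,y)$, and a variance estimate shows that one of these pairs usually consists of almost-primes. This device is due to Sun \cite{Sun}, and a related one appears in \cite{GP}.

\section{Preliminaries}

Throughout, $N$ is large, $P=N^{1/3}$ and $L=\log N$. The letters $p$ and $\ell$ denote primes, and $\tau$ is the divisor function. We put $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. Starred sums run over reduced residue classes, and $\E$ denotes an average. The letter $C$ denotes an absolute constant, not always the same.

\subsection{Jutila's circle method}

\begin{lemma}\label{lem:jutila}
Let $N^{1/2}\le Q\le N$, let $\mathcal Q$ be a non-empty set of integers in $[1,Q]$, and put $\Lambda=\sum_{q\in\mathcal Q}\varphi(q)$. Then the function
\[
\mathcal I(\alpha)=\frac{N}{2\Lambda}\sum_{q\in\mathcal Q}\ \ssum_{a\bmod q}\1_{\|\alpha-a/q\|\le1/N}
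\]
satisfies
\[
\int_0^1|1-\mathcal I(\alpha)|^2\,d\alpha\ll\frac{NQ^{2+\ee}}{\Lambda^2},\qquad \mathcal I(\alpha)\ll\frac{Q^2}{\Lambda}.
\]
\end{lemma}

The first estimate is due to Jutila \cite{Jut}. The second holds because the fractions $a/q$ are $Q^{-2}$-spaced.

\subsection{Classical estimates for cubes}

Let $S(q;a,v)=\sum_{x\bmod q}e_q(ax^3+vx)$.

\begin{lemma}\label{lem:classical}
Let $(a,q)=1$.
\begin{enumerate}
\item[(a)] We have $S(q;a,v)\ll q^\ee\min(q^{2/3},q^{1/2}(q,v))$ and $S(\ell;a,v)\ll\ell^{1/2}$.
\item[(b)] We have $S^*(q,a)\ll q^{1/2+\ee}$ and $S^*(\ell,a)\ll\ell^{1/2}$. Moreover $S^*(\ell^e,a)=0$ if $e\ge3$, or if $e=2$ and $\ell\ne3$.
\item[(c)] The equation $x_1^3+x_2^3=x_3^3+x_4^3$ has $O(X^{2+\ee})$ integer solutions with $|x_i|\le X$. It has $O(X^{5/3+\ee})$ solutions with $1\le x_i\le X$ and $\{x_1,x_2\}\ne\{x_3,x_4\}$.
\item[(d)] For each $A>0$ there is $B>0$ such that $\sum_{p\le P}e(\alpha p^3)\log p\ll PL^{-A}$, unless $|\alpha-b/d|\le L^B/N$ for some fraction with $d\le L^B$.
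\item[(e)] We have $\tau(n)^3\ll\sum_{d\mid n,\ d\le n^{1/4}}\tau(d)^C$.
\end{enumerate}
\end{lemma}

For (a) see \cite[Lemma 4.1 and Theorem 7.1]{Vau} and Weil's bound. For (b) and (d) see \cite[Chapter 8 and Theorem 10]{Hua}. Part (c) consists of Hua's lemma and a theorem of Hooley \cite{Ho80}, and (e) is in \cite{Lan}.

We next record the local densities of sums of three prime cubes. Put
\begin{equation}\label{eq:rho}
\begin{aligned}
\varrho(q,n)&=\frac{q}{\varphi(q)^3}\,\#\{\bx\in((\Z/q\Z)^\times)^3:\ N-x_1^3-x_2^3-x_3^3\equiv n\}\\
&=\sum_{d\mid q}\ \ssum_{b\bmod d}\Big(\frac{S^*(d,b)}{\varphi(d)}\Big)^3e_d(b(n-N)).
\end{aligned}
\end{equation}
This is multiplicative in $q$, and $\varrho(q,0)=\sum_{d\mid q}\mathfrak s(d)$. By Lemma \ref{lem:classical}(b), the value $\varrho(\ell^e,n)$ is the same for all $e\ge2$, and
\begin{equation}\label{eq:rho-bounds}
\varrho(\ell^e,n)=1+O(\ell^{-1/2}),\qquad \varrho(q,n)\ll\tau(q),\qquad \mathfrak s(q)\ll q^{-1/2+\ee}.
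\end{equation}
Hence $\mathfrak S(N)=\prod_\ell\mathfrak S_\ell$ with $\mathfrak S_\ell=1+O(\ell^{-3/2})$ and $\mathfrak S_2=1$. For $\ell>3$ we have $0\le\varrho(\ell,0)\le\ell$, so that
\[
\mathfrak S_\ell=1+\chi(\ell)\frac{\varrho(\ell,0)-1}{\ell}\ge\frac1\ell .
\]
Finally $\varrho(3,0)\le9/8$, which gives $\mathfrak S_3=\frac43-\frac49\varrho(3,0)+\frac19\varrho(9,0)\ge\frac56$. Thus
\begin{equation}\label{eq:S-size}
\mathfrak S_\ell\asymp1,\qquad \mathfrak S(N)\asymp1 .
\end{equation}

\subsection{Analysis of complete sums}

For a prime $p>3$, integers $n,k$ with $p\nmid n$, and $\bv\in\Z^3$, we define
\[
\K_p(\bv)=\K_p(\bv;n,k)=\frac1{p^2}\ssum_{a\bmod p}e_p(k\bar a-na)\prod_{i=1}^3S(p;a,v_i).
\]
Our estimates for $\K_p$ come from the following consequence of Deligne's work.

\begin{lemma}\label{lem:deligne}
Let $p>3$, $1\le s\le4$ and $n,a_1,\dots,a_s\in\F_p^\times$. Let $g(y,\bx)=\sum_ia_ix_i^3+g_1(y,\bx)$, where $g_1\in\F_p[y,x_1,\dots,x_s]$ has total degree at most $4$ and degree at most $2$ in $\bx$. Then
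\[
\sum_{y\in\F_p^\times}\sum_{\bx\in\F_p^s}e_p\big(g(y,\bx)-n\bar y^3\big)\ll p^{(s+1)/2}.
\]
The compactly supported cohomology attached to this sum vanishes outside degree $s+1$. This last assertion also holds for coefficients in a finite extension of $\F_p$.
\end{lemma}

\begin{proof}
The cubic part of $g$ in $\bx$ is a non-singular form independent of $y$. By \cite[\S3.7]{Del}, the cohomology of the sum over $\bx$ is concentrated in degree $s$, where it forms a sheaf $\mathcal F$ that is lisse on the whole $y$-line and pure of weight $s$. Let $\mathcal L$ be the Artin--Schreier sheaf of $-n/y^3$. Since $\mathcal F$ is lisse at $y=0$, the inertia group there acts on $\mathcal F\otimes\mathcal L$ through a non-trivial scalar character. So $H^2_c(\mathbb G_m,\mathcal F\otimes\mathcal L)=0$, and $H^0_c$ vanishes as well. The remaining group $H_c^1$ has weights at most $s+1$ by \cite[3.3.1]{Del}, and bounded dimension by \cite{Katz}.
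\end{proof}

For $g:\F_p\to\mathbb C$, the Gowers norm $\|g\|_{U^4}$ is defined by
\[
\|g\|_{U^4}^{16}=\E_{v,s_1,\dots,s_4}\prod_{\omega\in\{0,1\}^4}\mathcal C^{|\omega|}g(v+\omega_1s_1+\dots+\omega_4s_4),
\]
where $\mathcal C$ is complex conjugation. It dominates $|\E_vg(v)e_p(-\Pi(v))|$ for every polynomial $\Pi$ of degree at most $3$.

\begin{lemma}\label{lem:K}
Uniformly in $n$ and $k$, we have $\K_p(\bv)\ll1$. If $p\equiv2\bmod3$, then
\[
\E_{v_2,v_3\in\F_p}\|\K_p(\,\cdot\,,v_2,v_3)\|_{U^4}\ll p^{-1/16}.
\]
\end{lemma}

\begin{proof}
Write $a=\lambda\bar y^3$, sum over $y\in\F_p^\times$ and average over $\lambda\in\F_p^\times$. Since $S(p;\lambda\bar y^3,v)=S(p;\lambda,vy)$, we get
\begin{equation}\label{eq:K-y}
\K_p(\bv)=\E_\lambda\,\frac1{p^2}\sum_{y\ne0}\sum_{\bx\in\F_p^3}e_p\Big(k\bar\lambda y^3-n\lambda\bar y^3+\sum_{i=1}^3(\lambda x_i^3+v_iyx_i)\Big).
\end{equation}
The first claim follows from Lemma \ref{lem:deligne}. Now let $p\equiv2\bmod3$. Cubing is then a bijection, so \eqref{eq:K-y} holds with $\lambda=1$ and no average. Fix $v_2,v_3$ and put $K(v)=\K_p(v,v_2,v_3)$.

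We use the following theorem of Fouvry, Kowalski and Michel \cite[Theorem 1.3]{FKM}. The trace function of an arithmetically semisimple middle-extension sheaf on the affine line over $\F_p$, pure of weight $0$ and of bounded conductor, has the form
\begin{equation}\label{eq:FKM}
t(v)+\sum_j\beta_je_p(\Pi_j(v)),\qquad \|t\|_{U^4}\ll p^{-1/16},
\end{equation}
with $O(1)$ polynomials $\Pi_j$ of degree at most $3$ and with $\beta_j\ll1$.

By the last part of Lemma \ref{lem:deligne}, $K$ is the trace function of a single constructible sheaf on the $v$-line, namely a Tate twist of the fourth direct image with compact support. This sheaf is mixed of integer weights at most $0$ by \cite[3.3.1]{Del}. Its rank, number of singularities and Swan conductors are bounded by \cite[\S\S6--7]{SFFK}. On the open set where it is lisse, take its quotient of weight $0$ (see \cite[3.4.1]{Del}), semisimplify, and form the middle extension. This changes the trace function by $O(1)$ at $O(1)$ points and by $O(p^{-1/2})$ elsewhere. The change has $U^4$ norm $O(p^{-5/16})$, so $K$ itself has the form \eqref{eq:FKM}.

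We may assume that the $\Pi_j$ are distinct and have no constant terms. Correlating $K$ with $e_p(\Pi_j)$ and using Weil's bound, we find
\begin{equation}\label{eq:inverse}
\|K\|_{U^4}\ll p^{-1/16}+\max_{\deg\Pi\le3}|c(\Pi)|,\qquad c(\Pi)=\E_vK(v)e_p(-\Pi(v)).
\end{equation}
We estimate $c(\Pi)$ by inserting \eqref{eq:K-y}. If $\deg\Pi=3$, then Lemma \ref{lem:deligne} in the four variables $x_1,x_2,x_3,v$ gives $c(\Pi)\ll p^{-1/2}$. If $\deg\Pi=2$, we evaluate the Gauss sum over $v$ and apply that lemma with $s=3$, with the same result. If $\Pi(v)=\mu v$, the sum over $v$ forces $x_1=\mu\bar y$, and this replaces $n$ by $n-\mu^3$. The case $s=2$ then gives $c(\Pi)\ll p^{-1/2}$ unless $\mu^3=n$. In the remaining case,
\[
c(\Pi)=T(v_2,v_3):=\frac1{p^2}\ssum_{a\bmod p}e_p(k\bar a)S(p;a,v_2)S(p;a,v_3).
\]
Since $\E_vS(p;a,v)\overline{S(p;a',v)}=p\1_{a=a'}$, the mean square of $T$ is $(p-1)/p^2$. Averaging \eqref{eq:inverse} over $v_2,v_3$ completes the proof.
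\end{proof}

The next lemma is the form of the Graham--Ringrose argument that we need.

\begin{lemma}\label{lem:GR}
Let $g,b_1,\dots,b_4:\Z\to\mathbb C$ be $O(1)$. Suppose that $g$ has period $p$, and that $b_j$ has a period $q_j\le R$ with $p\nmid q_j$. For every interval $I$ of integers, we have
\[
\sum_{v\in I}g(v)b_1(v)\cdots b_4(v)\ll|I|\,\|g\|_{U^4}+pR .
\]
\end{lemma}

\begin{proof}
Replace $v$ by $v+q_1s_1+\dots+q_4s_4$ and average over $1\le s_j\le p$. This costs $O(pR)$. For fixed $v$, the factor $b_j$ does not depend on $s_j$. Four applications of the Cauchy--Schwarz inequality remove $b_1,\dots,b_4$ in turn and duplicate the variables $s_j$. Each $q_js_j$ runs over $\F_p$, so the average over the $s_j$ is $O(\|g\|_{U^4})$.
\end{proof}

\subsection{Large values of cubic Weyl sums}

\begin{lemma}\label{lem:tail}
There is an absolute constant $\ell_0$ with the following property. Let $q\le P^{1/4}$ be a product of $t$ distinct primes $\ell\equiv1\bmod3$ with $\ell>\ell_0$. Let $g(\alpha)=\sum_{1\le x\le P}c_xe(\alpha x^3)$, where $|c_x|\le1$ and $c_x=0$ unless $(x,q)=1$. Then
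\[
\int_{\{\alpha\in[0,1]:\ |g(\alpha)|^2>2qP\}}|g(\alpha)|^4\,d\alpha\ll(3/8)^tP^2 .
\]
\end{lemma}

\begin{proof}
Let $b$ be a function on $\F_\ell$ supported on the non-zero cubes, and put $\hat b(a)=\sum_yb(y)e_\ell(ay)$. By Hasse's bound, each $n\ne0$ is a difference of two non-zero cubes in at most $\ell/9+O(\ell^{1/2})$ ways. Separating $n=0$ and using Cauchy's inequality for the other $n$, we obtain
\[
\sum_a|\hat b(a)|^4=\ell\sum_n\Big|\sum_{y-y'=n}b(y)\overline{b(y')}\Big|^2\le\ell\Big(1+\frac\ell9+O(\ell^{1/2})\Big)\|b\|_2^4\le\frac{\ell^2}{8}\|b\|_2^4
\]
for $\ell>\ell_0$. Here $\|b\|_2^2=\sum_y|b(y)|^2$. By Minkowski's inequality, the $2\to4$ norm of a tensor product of linear maps is at most the product of their $2\to4$ norms. Hence every function $b$ on $\Z/q\Z$ supported on the cubes of units satisfies
\begin{equation}\label{eq:restriction}
\sum_{a\bmod q}|\hat b(a)|^4\le8^{-t}q^2\|b\|_2^4 .
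\end{equation}

Take $b(y)=\sum_{x^3\equiv y\bmod q}c_xe(\alpha x^3)$. Then $\hat b(a)=g(\alpha+a/q)$, and $\|b\|_2^2$ equals
\[
G(\alpha):=\frac1q\sum_{a\bmod q}\Big|g\Big(\alpha+\frac aq\Big)\Big|^2=\sum_{x^3\equiv y^3\bmod q}c_x\overline{c_y}\,e(\alpha(x^3-y^3)).
\]
The function $G$ has period $1/q$ and constant term $G_0\le P$. If $|g(\alpha)|^2>2qP$, then $G(\alpha)>2P$, and on the latter set $G\le2(G-G_0)$. By \eqref{eq:restriction}, the integral in the lemma is at most
\[
\int_{G>2P}|g|^4=\frac1q\int_{G>2P}\sum_{a\bmod q}\Big|g\Big(\alpha+\frac aq\Big)\Big|^4d\alpha\le4\cdot8^{-t}q\int_0^1(G-G_0)^2 .
\]
The last integral is at most the number of solutions of
\[
x^3-y^3=x'^3-y'^3\ne0,\qquad x^3\equiv y^3\bmod q,
\]
in positive integers up to $P$ coprime to $q$. There are $O(3^tP^2/q)$ solutions with $(x,y)=(x',y')$. By Lemma \ref{lem:classical}(c), the number of other solutions is $O(P^{5/3+\ee})=O(P^2/q)$.
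\end{proof}

\section{A binary quadratic form and three cubes}

Let $\delta>0$ be a small absolute constant and put $H=N^\delta$. Let $B(\bu)$ be an integral binary quadratic form with discriminant $\Delta\ne0$ and with coefficients at most $H$ in absolute value. For $\by=(\bu,\bx)$, write
\[
F(\by)=B(\bu)+x_1^3+x_2^3+x_3^3 .
\]
Fix a smooth function $w_1:\R\to[0,1]$ that is supported in $[-2,2]$ and equals $1$ on $[0,1]$. Let $w_0:\R^2\to[0,1]$ be smooth and supported in $H^{-1}\le|\bu|\le H$, with derivatives of order $j$ bounded by $O_j(H^j)$. Put
\[
w(\by)=w_0(\bu)w_1(x_1)w_1(x_2)w_1(x_3),\qquad w_N(\by)=w(\bu/\sqrt N,\bx/P).
\]
The real density and the $\ell$-adic density of a compact open set $\mathcal A\subset\Z_\ell^5$ are
\[
\mathfrak J=\lim_{\lambda\to0}\frac1{2\lambda}\int_{|F-1|<\lambda}w(\by)\,d\by,\qquad
\sigma_\ell(\mathcal A)=\lim_{e\to\infty}\ell^e\meas\{\by\in\mathcal A:\ \ell^e\mid F(\by)-N\}.
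\]

\begin{prop}\label{prop:count}
If $\delta$ is sufficiently small, then for $1\le h\le H$ and $\by_0\in\Z^5$ we have
\[
\sum_{\substack{F(\by)=N\\ \by\equiv\by_0\bmod h}}w_N(\by)=N\mathfrak J\prod_\ell\sigma_\ell(\by_0+h\Z_\ell^5)+O(N^{1-10\delta}).
\]
\end{prop}

In the proof, $X\lesssim X'$ means $X\ll H^CX'$ with $C$ independent of $\delta$. This absorbs factors $N^\ee$. We say that terms are negligible unless $X\lesssim X'$ if those with $X>H^CX'$ contribute $O(N^{-100})$. Put
\[
Y=N^{1/40000},\qquad C_0=N^{1/2}Y^{-1},\qquad Q=N^{1/2}Y^6 .
\]
It suffices to prove the formula with an error $\lesssim NY^{-2}$.

Write $\by_0=(\bu_0,r_1,r_2,r_3)$ and
\[
\theta(\alpha)=\sum_{\bu\equiv\bu_0\bmod h}w_0\Big(\frac{\bu}{\sqrt N}\Big)e(\alpha B(\bu)),\qquad
f_i(\alpha)=\sum_{x\equiv r_i\bmod h}w_1\Big(\frac xP\Big)e(\alpha x^3).
\]
For $(b,c)=1$, Poisson summation modulo $hc$ gives
\begin{equation}\label{eq:poisson}
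\begin{aligned}
\theta\Big(\frac bc+z\Big)&=\frac1{(hc)^2}\sum_{\bs\in\Z^2}G(c;b,\bs)I_0\Big(z,\frac{\bs}{hc}\Big),\\
f_i\Big(\frac bc+z\Big)&=\frac1{hc}\sum_{v\in\Z}T_i(c;b,v)I_1\Big(z,\frac v{hc}\Big),
\end{aligned}
\end{equation}
where
\begin{align*}
G(c;b,\bs)&=\sum_{\substack{\bu\bmod hc\\ \bu\equiv\bu_0\bmod h}}e_c(bB(\bu))e_{hc}(\bs\cdot\bu),\\
T_i(c;b,v)&=\sum_{\substack{x\bmod hc\\ x\equiv r_i\bmod h}}e_c(bx^3)e_{hc}(vx),
\end{align*}
and $I_0(z,\cdot)$ and $I_1(z,\cdot)$ are the Fourier transforms of $w_0(\bu/\sqrt N)e(zB(\bu))$ and $w_1(x/P)e(zx^3)$.

Stationary phase for a non-degenerate quadratic form gives $I_0(z,\cdot)\lesssim N/(1+N|z|)$. By integration by parts, the terms of the first sum in \eqref{eq:poisson} are negligible unless
\begin{equation}\label{eq:s-range}
|\bs|\lesssim c(1+N|z|)N^{-1/2}.
\end{equation}
Since $w_0$ vanishes near the origin, $I_0(z,\mathbf 0)$ is negligible unless $N|z|\lesssim1$. We always have $I_1\ll P$. When $N|z|\lesssim1$, the terms of the second sum are negligible unless $|v|\lesssim c/P$.

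We next factor the complete sums. Write $c=c_1c_2$, where $c_1$ is the product of the primes that divide $c$ exactly once and do not divide $6h\Delta N$. The Chinese remainder theorem and the evaluation of the binary Gauss sum modulo $c_1$ give
\begin{equation}\label{eq:factor}
\begin{aligned}
G(c;b,\bs)&=\Big(\frac{\Delta}{c_1}\Big)c_1\,e_{c_1}(k_\bs\bar b)\,G'(b,\bs),\\
T_i(c;b,v)&=S(c_1;bh^3c_2^2,v)\,T_i'(b,v).
\end{aligned}
\end{equation}
Here $k_\bs$ does not depend on $b$, and $k_{\mathbf 0}=0$. The sums $G'$ and $T_i'$ have the same shape as $G$ and $T_i$ with $c_2$ in place of $c$, and they depend on $b$ only modulo $c_2$.

Squaring and differencing give $G'\lesssim c_2$. In $T_i'$ we detect the congruence modulo $h$ by additive characters. This expresses $T_i'$ through at most $h$ sums $S(c_2;bc_1^2,v')$ with $hv'\equiv v\bmod c_2$. As $(c_2,v')$ divides $(c_2,v)$, Lemma \ref{lem:classical}(a) gives
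\begin{equation}\label{eq:T-prime}
T_i'(b,v)\ll hc_2^\ee\min\big(c_2^{2/3},c_2^{1/2}(c_2,v)\big).
\end{equation}
Finally, if $n$ and $\lambda$ are coprime to $c_1$, then for every $k$ we have
\begin{equation}\label{eq:K-factor}
\ssum_{b\bmod c_1}e_{c_1}(k\bar b-nb)\prod_{i=1}^3S(c_1;\lambda b,v_i)=c_1^2\prod_{\ell\mid c_1}\K_\ell(\bv;n_\ell,k_\ell),
\end{equation}
where $n_\ell$ and $k_\ell$ are independent of $\bv$ and $\ell\nmid n_\ell$. This follows from the identity $S(qq';a,v)=S(q;aq'^2,v)S(q';aq^2,v)$ for coprime $q,q'$.

Let $\mathfrak M$ be the set of $\alpha\in\R/\Z$ such that $\|c\alpha\|\le C_0/N$ for some $1\le c\le C_0$, and let $\mathfrak m$ be its complement. Put $R_0=N^{1/100}$ and $R_1=(Q/R_0)^{1/4}$. We apply Lemma \ref{lem:jutila} to the set $\mathcal Q$ of products $q=pq_1q_2q_3q_4$ of five distinct primes not dividing $N$, with
\[
p\equiv2\bmod3,\qquad R_0/2<p\le R_0,\qquad R_1/2<q_j\le R_1 .
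\]
Then $\varphi(q)\asymp q\asymp Q$ and $\Lambda\gg Q^2L^{-5}$. For small $\delta$, every $q\in\mathcal Q$ is coprime to $6h\Delta N$. With $\Phi(\alpha)=\theta(\alpha)f_1(\alpha)f_2(\alpha)f_3(\alpha)e(-N\alpha)$, the sum in Proposition \ref{prop:count} is $S_0+S_1+S_2$, where
\[
S_0=\int_{\mathfrak M}\Phi,\qquad S_1=\int_{\mathfrak m}\mathcal I\,\Phi,\qquad S_2=\int_{\mathfrak m}(1-\mathcal I)\Phi .
\]

\subsection{Evaluation of $S_0$}

The set $\mathfrak M$ is the disjoint union of the arcs $\alpha=b/c+z$ with $(b,c)=1$, $c\le C_0$ and $|z|\le C_0/(cN)$. On these arcs \eqref{eq:s-range} reads $|\bs|\lesssim Y^{-1}$, so only $\bs=\mathbf 0$ contributes when $\delta$ is small. We may therefore assume that $N|z|\lesssim1$. By \eqref{eq:factor}--\eqref{eq:K-factor} and Lemma \ref{lem:K},
\begin{equation}\label{eq:b-sum}
\ssum_{b\bmod c}e_c(-bN)G(c;b,\mathbf 0)\prod_iT_i(c;b,v_i)\lesssim c^\ee c_1^3c_2^2\prod_i\min\big(c_2^{2/3},c_2^{1/2}(c_2,v_i)\big).
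\end{equation}
Each $c_2$ is a squarefull number times a divisor of $6h\Delta N$. So the number of possible $c_2\le X$ is $\lesssim X^{1/2}$.

We first consider $\bv\ne\mathbf 0$. The sum of $c_2^{1/2}(c_2,v)$ over $0<|v|\lesssim c/P$ is $\lesssim U:=c_2^{1/2}c/P$. Hence these terms contribute
\begin{align*}
&\lesssim\sum_{c\le C_0}\frac{P^3}{c^5}c_1^3c_2^2\big(U^3+Uc_2^{4/3}\big)
=\sum_{c\le C_0}\Big(c_1c_2^{3/2}+\frac{P^2}{c_1c_2^{1/6}}\Big)\\
&\lesssim C_0^2+P^2C_0^{1/3}\ll NY^{-2}.
\end{align*}

The term $\bv=\mathbf 0$ contributes
\[
\sum_{c\le C_0}A(c)\int_{|z|\le C_0/(cN)}I_0(z,\mathbf 0)I_1(z,0)^3e(-Nz)\,dz,
\]
where $A(c)$ is $(hc)^{-5}$ times the left side of \eqref{eq:b-sum} at $\bv=\mathbf0$. We have $A(c)\lesssim c^\ee c_1^{-2}c_2^{-1}$, and therefore $\sum_{c>X}|A(c)|\lesssim X^{-1/3}$. The integral is always $\lesssim N$. For $c\le C_0H^{-C}$ it may be extended to $\R$ with negligible error, and it then equals $N\mathfrak J$ by Fourier inversion. The complete series $\sum_cA(c)$ is the product of the local densities. Thus
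\begin{equation}\label{eq:S0}
S_0-N\mathfrak J\prod_\ell\sigma_\ell(\by_0+h\Z_\ell^5)\lesssim NY^{-2}.
\end{equation}

\subsection{Estimation of $S_2$}

By Dirichlet's theorem, write $\alpha=b/c+z$ with $(b,c)=1$, $c\le N^{1/2}$ and $c|z|\le N^{-1/2}$. Then \eqref{eq:s-range} leaves $\lesssim1$ values of $\bs$, so that $\theta(\alpha)\lesssim N/(c+cN|z|)$. If $\alpha\in\mathfrak m$, then $c+cN|z|>C_0$, and hence $\theta(\alpha)\lesssim N^{1/2}Y$.

The two bounds in Lemma \ref{lem:jutila} give $\|1-\mathcal I\|_4^4\lesssim N/Q^2=Y^{-12}$. Lemma \ref{lem:classical}(c) gives $\|f_i\|_4\lesssim P^{1/2}$. By H\"older's inequality,
\begin{equation}\label{eq:S2}
S_2\lesssim N^{1/2}Y\cdot Y^{-3}P^{3/2}=NY^{-2}.
\end{equation}

\subsection{Estimation of $S_1$}

By the definition of $\mathcal I$, we have
\begin{equation}\label{eq:S1-start}
S_1\ll\frac1Q\max_{q\in\mathcal Q}\ \sup_{|z|\le1/N}\Big|\ssum_{a\bmod q}(\1_{\mathfrak m}\Phi)\Big(\frac aq+z\Big)\Big|.
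\end{equation}
Fix $q$ and $z$. For a function $\phi$ on $(\Z/q\Z)^\times$, let $\|\phi\|_*$ be the least value of $\sum_k|\lambda_k|$ over all expansions $\phi(a)=\sum_k\lambda_ke_q(k\bar a)$. This norm is submultiplicative.

For $c=q$ we have $c_1=q$ and $c_2=1$. Hence \eqref{eq:poisson}, \eqref{eq:s-range} and \eqref{eq:factor} give
\begin{equation}\label{eq:theta-norm}
\|\theta(\,\cdot\,/q+z)\|_*\lesssim\frac Nq\cdot\frac{q^2}{N}\le Q .
\end{equation}

We next treat the indicator function. The point $a/q+z$ lies in $\mathfrak M$ if and only if there are integers $c$ and $l$ such that
\[
1\le c\le C_0,\qquad |l/q+cz|\le C_0/N,\qquad c\equiv l\bar a\bmod q .
\]
These conditions force $|l|\le2QC_0/N=2Y^5$, and also $l\ne0$ because $q>C_0$. For fixed $l$, the two inequalities confine $c$ to an interval. The existence of $c$ then says that $l\bar a/q$ lies in a certain arc of $\R/\Z$, that is, that $\bar a/q$ lies in a union of $|l|$ arcs. Consequently $a/q+z\in\mathfrak m$ if and only if $\bar a/q$ lies in a certain disjoint union of $O(Y^{10})$ arcs. The indicator function of an interval modulo $q$ has Fourier coefficients with sum of absolute values $O(\log q)$. Therefore
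\begin{equation}\label{eq:minor-norm}
\|\1_{\mathfrak m}(\,\cdot\,/q+z)\|_*\lesssim Y^{10}.
\end{equation}

It remains to bound, uniformly in $k\in\Z$, the sum
\[
\Sigma_k=\ssum_{a\bmod q}e_q(k\bar a-Na)\prod_{i=1}^3f_i\Big(\frac aq+z\Big).
\]
Put $V=H^Cq/P$. By \eqref{eq:poisson}, \eqref{eq:factor} and \eqref{eq:K-factor}, up to a negligible error,
\[
\Sigma_k=\frac{1}{h^3q}\sum_{|v_i|\le V}\K_p(\bv)\prod_{j=1}^4\K_{q_j}(\bv)\prod_{i=1}^3T_i'(v_i)I_1\Big(z,\frac{v_i}{hq}\Big),
\]
where now each $T_i'$ has modulus $1$ and period $h$.

Fix $v_2$ and $v_3$. The derivative of $I_1(z,\cdot)$ is $O(P^2)$, so $I_1(z,v_1/(hq))$ has total variation $\lesssim P$ on $|v_1|\le V$. We remove this factor by partial summation. We then apply Lemma \ref{lem:GR} with $g=\K_p(\,\cdot\,,v_2,v_3)$ and periods $hq_1,q_2,q_3,q_4$, including $T_1'$ in $b_1$. Since $V>p$, Lemma \ref{lem:K} handles the sum over $v_2$ and $v_3$. As $pR_1\le N^{0.14}$ and $V\ge N^{1/6}$, we obtain
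\[
\Sigma_k\lesssim\frac{P^3V^3}{q}\Big(p^{-1/16}+\frac{pR_1}{V}\Big)\lesssim Q^2N^{-1/1600}=NY^{-13}.
\]
Together with \eqref{eq:S1-start}--\eqref{eq:minor-norm}, this gives $S_1\lesssim NY^{-3}$. In view of \eqref{eq:S0} and \eqref{eq:S2}, Proposition \ref{prop:count} is proved. The constant $\delta$ is fixed from now on.

\subsection{The sifted count}

We now assume that $B=ku_1u_2$ or $B=k(u_1^2+u_2^2)$. Let $W_0$ be a large absolute constant, and fix $0<\kappa\le\delta/2$ and an integer $W\ge W_0$. Suppose that $1\le k\le H^{1/4}$ and that all prime factors of $k$ are less than $N^\kappa$. We call $\ell$ \emph{good} if $\ell>W$ and $\ell\nmid k$. For each $\ell<N^\kappa$, let $\mathcal U_\ell\subset\Z_\ell^2$ be as follows.
\begin{itemize}
\item If $\ell\le W$, it is a union of classes modulo $\ell^W$.
\item If $\ell>W$ and $\ell\mid k$, it is a union of classes modulo $\ell$.
\item If $\ell$ is good, it consists of the $\bu$ whose reduction avoids $t_\ell$ given distinct lines through the origin of $\F_\ell^2$, where $0\le t_\ell\le4$.
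\end{itemize}
Put $\mathcal A_\ell=\mathcal U_\ell\times(\Z_\ell^\times)^3$ and $\sigma_\ell=\sigma_\ell(\mathcal A_\ell)$. By \eqref{eq:rho},
\begin{equation}\label{eq:sigma}
\sigma_\ell=\Big(1-\frac1\ell\Big)^3\int_{\mathcal U_\ell}\varrho(\ell^2,B(\bu))\,d\bu .
\end{equation}

\begin{prop}\label{prop:sieve}
For good $\ell<N^\kappa$, we have $\sigma_\ell=(1-1/\ell)^{3+t_\ell}(1+O(\ell^{-3/2}))$. If $N$ is large in terms of $\kappa$ and $W$, then
\[
\sum_{\substack{F(\by)=N\\ \by\in\mathcal A_\ell\ (\ell<N^\kappa)}}w_N(\by)=\big(1+O(e^{-\delta/(2\kappa)})\big)N\mathfrak J\prod_{\ell<N^\kappa}\sigma_\ell+O(N^{1-4\delta}).
\]
The implied constants do not depend on $\kappa$ or $W$.
\end{prop}

\begin{proof}
Let $\ell$ be good. We have
\[
\sigma_\ell(\mathcal A)=\sum_{e\ge0}\ \ssum_{b\bmod\ell^e}\int_{\mathcal A}e_{\ell^e}\big(b(F(\by)-N)\big)\,d\by .
\]
Take $\mathcal A=\mathcal A_\ell$ or $\mathcal A=\Z_\ell^5$. When $e=1$, the integral over $\bu$ is $O(1/\ell)$, so this term is $O(\ell^{-3/2})$. By Lemma \ref{lem:classical}, the terms with $e\ge2$ vanish in the first case and are $O(\ell^{-e(1-\ee)})$ in the second. This proves the first claim. It also shows that $\sigma_\ell(\Z_\ell^5)=1+O(\ell^{-3/2})$, and that
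\[
0\le1-\sigma_\ell/\sigma_\ell(\Z_\ell^5)\le8/\ell .
\]

Impose the conditions at the primes that are not good. They are congruence conditions to a modulus $h_0\ll_Wk$. Let $d\le H^{1/2}$ be a product of distinct good primes less than $N^\kappa$. Summing Proposition \ref{prop:count} over at most $H^5$ classes modulo $h_0d$, we see that the solutions with $\by\notin\mathcal A_\ell$ for all $\ell\mid d$ have total weight
\[
N\mathfrak J\prod_{\ell\text{ not good}}\sigma_\ell\prod_{\ell\text{ good}}\sigma_\ell(\Z_\ell^5)\prod_{\ell\mid d}\Big(1-\frac{\sigma_\ell}{\sigma_\ell(\Z_\ell^5)}\Big)+O(N^{1-5\delta}).
\]
This is a sieve problem of dimension at most $8$, with level $H^{1/2}$ and sifting limit $N^\kappa$. The fundamental lemma \cite[Chapter 6]{FI} evaluates the sifted sum with relative error $O(e^{-s})$, where $s=\delta/(2\kappa)$, plus the sum of the remainders. The primes $\ell\ge N^\kappa$ contribute a factor $1+O(N^{-\kappa/2})$.
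\end{proof}

We shall also need a bound for $\mathfrak J$. Suppose that the image of the measure $w_0(\bu)\,d\bu$ under $B$ has density at most $\rho$ and is supported in $[-T,T]$. The set of $\bx\in[-2,2]^3$ with $|1-x_1^3-x_2^3-x_3^3|\le T$ has volume $O(\min(1,T))$. Hence
\begin{equation}\label{eq:J}
\mathfrak J\ll\rho\min(1,T).
\end{equation}

\section{Proof of Theorem \ref{T1}}

Put
\[
\gamma=\Gamma(4/3)^3,\qquad \eta=1/1000,\qquad Z=\exp(L^\eta),\qquad Q_0=N^{1/2}/Z .
\]
For $m\ge1$, let
\[
a(m)=\sum_{\substack{p_1^3+p_2^3+p_3^3=N-m\\ p_i>N^{3/10}}}\log p_1\log p_2\log p_3 .
\]
Estimating trivially the terms with $x=y=0$ or with some $p_i\le N^{3/10}$, we have
\begin{equation}\label{eq:R-a}
R(N)=\sum_mr(m)a(m)+O(N^{29/30+\ee}).
\end{equation}
Theorem \ref{T2} requires a slightly more general sum. We call an integer $M$ \emph{admissible} if it is squarefree, $1\le M\le Z$, and all its prime factors exceed $L^3$. Then $\sum_{\ell\mid M}\ell^{-1/2}\ll1/L$. We shall evaluate $\sum_nr(n)a(Mn)$ for such $M$.

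\begin{lemma}\label{lem:crude}
For $d\le N^{3/10}$ and $X\ge N^{2/3}$, we have
\[
\sum_{d\mid m}a(m)\ll\frac{\tau(d)}{d}NL^3,\qquad \sum_ma(m)\tau(m)^3\ll NL^C,\qquad \sum_{m\le X}a(m)\ll XL^3 .
\]
\end{lemma}

\begin{proof}
The primes $p_i$ are coprime to $d$. Counting integers in residue classes and using \eqref{eq:rho-bounds} gives the first bound. The second follows from it by Lemma \ref{lem:classical}(e). For the third we may assume that $X\le N/2$. The largest $p_i$ is then $\gg P$, so it has $O(1+X/P^2)$ possible values once the other two are chosen.
\end{proof}

\subsection{Distribution in arithmetic progressions}

Let
\[
E(q)=\max_{n\bmod q}\ \sup_{0\le y\le N}\Big|\sum_{\substack{m\le y\\ m\equiv n\bmod q}}a(m)-\gamma y\frac{\varrho(q,n)}{q}\Big|,
\]
and define $E^*(q)$ in the same way with $n$ restricted by $q\mid4n$.

\begin{prop}\label{prop:BV}
For every $A>0$, we have
\[
\sum_{q\le Q_0}E(q)\ll_ANL^{-A},\qquad \sum_{q\le Q_0}\tau(q)E^*(q)\ll_ANL^{-A}.
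\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:crude} and \eqref{eq:rho-bounds},
\[
\sum_{q\le Q_0}\tau(q)^2E^*(q)\ll\sum_ma(m)\tau(4m)^3+NL^C\ll NL^C .
\]
So the second estimate follows from the first by Cauchy's inequality.

Put $A_y(\alpha)=\sum_{m\le y}a(m)e(\alpha m)$. Using additive characters and \eqref{eq:rho}, we get
\[
\sum_{q\le Q_0}E(q)\ll L\sum_{d\le Q_0}\frac1d\ssum_{b\bmod d}\sup_y\Big|A_y\Big(\frac bd\Big)-\gamma y\,e_d(bN)\Big(\frac{S^*(d,-b)}{\varphi(d)}\Big)^3\Big|.
\]
Let $B$ be large in terms of $A$. The region $x_i>0$, $x_1^3+x_2^3+x_3^3\le y$ has volume $\gamma y$. Hence the Siegel--Walfisz theorem shows that the terms with $d\le L^B$ contribute $O(NL^{-A})$. For $d>L^B$ we estimate the two terms separately. By Lemma \ref{lem:classical}(b), the second contributes $O(NL^{1-B/3})$. For the first, put
\[
f(\alpha)=\sum_{N^{3/10}<p\le P}e(\alpha p^3)\log p .
\]
By orthogonality, $A_y(b/d)\ll\int_0^1|f(\alpha)|^3\min(N,\|\alpha+b/d\|^{-1})\,d\alpha$. It therefore suffices to prove, for $L^B\le D\le Q_0$, that
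\begin{equation}\label{eq:BV-goal}
\int_0^1|f|^3\Psi\ll DNL^{-A-2},\qquad
\Psi(\alpha)=\sum_{D<d\le2D}\ \ssum_{b\bmod d}\min\Big(N,\frac1{\|\alpha-b/d\|}\Big).
\end{equation}

The fractions in $\Psi$ are $(2D)^{-2}$-spaced. Let $\mathfrak N$ be the set of points within $1/(8D^2)$ of one of them. Then $\Psi\ll N$ everywhere, $\Psi\ll D^2L$ outside $\mathfrak N$, and $\int_0^1\Psi\ll D^2L$.

For $n\ne0$, the $n$th Fourier coefficient of $\Psi$ is $O(L)$ times a sum of Ramanujan sums, which satisfies
\[
\Big|\sum_{D<d\le2D}c_d(n)\Big|\le\sum_{e\mid n}e\cdot\frac{2D}{e}=2D\tau(|n|).
\]
Lemma \ref{lem:classical}(e) shows that the sum of $\tau(|p^3-p'^3|)$ over distinct primes in $(N^{3/10},P]$ is $O(P^2L^C)$. Hence
\begin{equation}\label{eq:local-L2}
\int_0^1|f|^2\Psi\ll(D^2P+DP^2)L^C .
\end{equation}

Suppose first that $D\le P$. A fraction with denominator at most $L^B$ is at distance at least $1/(2DL^B)$ from every $b/d$ in $\Psi$. So it is at distance more than $L^B/N$ from $\mathfrak N$. By Lemma \ref{lem:classical}(d), we have $f\ll PL^{-A'}$ on $\mathfrak N$, where $A'$ can be made as large as we wish by the choice of $B$. By \eqref{eq:local-L2}, the set $\mathfrak N$ contributes $O(DNL^{C-A'})$ to \eqref{eq:BV-goal}. Lemma \ref{lem:classical}(c) gives $\int_0^1|f|^3\ll P^{3/2}L^3$, so the complement of $\mathfrak N$ contributes $O(DP^{5/2}L^4)$. Both bounds are acceptable.

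Suppose now that $P<D\le Q_0$. Let $t=\lfloor L^{\eta/2}\rfloor$, and let $q$ be the product of the first $t$ primes $\ell\equiv1\bmod3$ exceeding $\ell_0$. Then $\log q\ll t\log t$, so $q\le Z^{1/4}$. The set on which $|f|^2\le2qPL^2$ contributes
\[
\ll(qP)^{3/2}D^2L^4\ll DNZ^{-1/2}.
\]
On its complement we use Cauchy's inequality and apply Lemma \ref{lem:tail} to $f/L$. By \eqref{eq:local-L2} and the bound $\Psi\ll N$, this part is
\[
\ll\Big(N\int_0^1|f|^2\Psi\Big)^{1/2}\big((3/8)^tP^2L^4\big)^{1/2}\ll DNL^C(3/8)^{t/2}.
\]
This proves \eqref{eq:BV-goal}.
\end{proof}

\subsection{Divisors near the square root}

Fix a smooth even function $\psi:\R\to[0,1]$, supported in $[-1,1]$, such that $\sum_{j\in\Z}\psi(t-j)=1$. Put $J=\lceil5L^\eta\rceil$ and
\[
r_j(n)=\sum_{uv=n}\chi(u)\psi\Big(\log\frac uv-j\Big),
\]
so that $r(n)=4\sum_jr_j(n)$.

\begin{prop}\label{prop:middle}
For admissible $M$, we have
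\[
\sum_{|j|\le J}\sum_na(Mn)|r_j(n)|\ll\frac NML^{-1/20}.
\]
\end{prop}

\begin{proof}
Fix $j$, and put $z=\exp(L^{9/10})$ and $\delta_1=\delta/10$. Let $\mathcal S$ be the set of positive integers all of whose prime factors are less than $z$. Write $n=n_0n_1$, where $n_0\in\mathcal S$ and $n_1$ has no prime factor less than $z$.

We first discard two sets of $n$, using $|r_j(n)|\le\tau(n)$. By Lemma \ref{lem:crude}, those with $n\le N^{1-\delta_1}$ contribute $O(N^{1-\delta_1/2})$. If $n_0>N^{\delta_1}$, then $n$ has a divisor $d\in\mathcal S$ with $N^{\delta_1}<d\le zN^{\delta_1}$. By Rankin's trick, the sum of $\tau(d)/d$ over such $d$ is $O(L^2\exp(-\delta_1L^{1/10}))$. By Lemma \ref{lem:crude} and Cauchy's inequality, these $n$ contribute $O(NL^C\exp(-\delta_1L^{1/10}/2))$. Both bounds are $O(N/(ML))$, because $M\le\exp(L^{1/1000})$.

For the remaining $n$, define
\begin{align*}
\Delta(n_0;t)&=\sum_{u_0v_0=n_0}\chi(u_0)\psi\Big(\log\frac{u_0}{v_0}-t\Big),\\
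\Delta^*(n_0)&=\sum_{i\in\Z}\ \max_{|t-i|\le1}|\Delta(n_0;t)|.
\end{align*}
Then
\begin{equation}\label{eq:rj-split}
|r_j(n)|\le\sum_{u_1v_1=n_1}\Big|\Delta\Big(n_0;j-\log\frac{u_1}{v_1}\Big)\Big|.
\end{equation}
In a non-zero term, both $u_1$ and $v_1$ lie between $N^{1/2-2\delta_1}$ and $N^{1/2+\delta_1}$. We place them in boxes $U<u_1\le eU$, $V<v_1\le eV$, where $U$ and $V$ are integer powers of $e$.

For each box we apply Proposition \ref{prop:sieve} to the form $ku_1v_1$, with $k=Mn_0$, $\kappa=\delta/2$ and $W=W_0$. At the good primes $\ell<z$ we remove the two coordinate axes, and at all other primes we take $\mathcal U_\ell=\Z_\ell^2$. Let $w_0$ be a smooth majorant of the box, scaled by $N^{-1/2}$ and supported in a box with comparable endpoints. In \eqref{eq:J} we may take $\rho\ll1/k$ and $T\ll kUV/N$, so that $\mathfrak J\ll UV/N$. At the primes that are not good we use \eqref{eq:sigma} and \eqref{eq:rho-bounds}. Since $UV\gg N^{1-2\delta_1}$, we obtain
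\[
\sum_{u_1,v_1}a(Mn_0u_1v_1)\ll L^3\Big(\frac{g(n_0)UV}{L^3(\log z)^2}+N^{1-4\delta}\Big)\ll\frac{g(n_0)UV}{(\log z)^2}.
\]
Here $u_1,v_1$ run over the integers in the box with no prime factor less than $z$, and $g(n)=\prod_{\ell\mid n}(1+C\ell^{-1/2})$.

For a fixed value of $U/V$, the sum of $UV$ over the boxes that occur is a geometric series, and is $O(N/(Mn_0))$. By \eqref{eq:rj-split}, the remaining $n$ therefore contribute
\begin{equation}\label{eq:middle-reduced}
\ll\frac{N}{M(\log z)^2}\sum_{n\in\mathcal S}\frac{g(n)\Delta^*(n)}{n}.
\end{equation}

We have two bounds for $\Delta^*(n)$. The first is the trivial bound $\Delta^*(n)\ll\tau(n)$. For the second, note that $\Delta(n;\cdot)$ is supported in $|t|\le1+\log n$. The inequalities of Cauchy and Sobolev, followed by Plancherel's theorem, give
\[
\Delta^*(n)^2\ll\log(2n)\int_\R\big(|\Delta(n;t)|^2+|\partial_t\Delta(n;t)|^2\big)dt\ll I(n)\log(2n),
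\]
where
\[
I(n)=\int_\R\frac{|\tau(n;\xi)|^2}{(1+|\xi|)^{4}}\,d\xi,\qquad \tau(n;\xi)=\sum_{uv=n}\chi(u)\Big(\frac uv\Big)^{i\xi}.
\]
The function $\tau(n;\xi)$ is multiplicative, and $|\tau(\ell;\xi)|^2=2+2\chi(\ell)\cos(2\xi\log\ell)$ for odd $\ell$. Hence
\[
\sum_{n\in\mathcal S}\frac{g(n)|\tau(n;\xi)|^2}{n}\ll(\log z)^2\Big|L\Big(1+\frac1{\log z}+2i\xi,\chi\Big)\Big|^2\ll(\log z)^2(1+|\xi|)^2 .
\]
It follows that $\sum_{n\in\mathcal S}g(n)I(n)/n\ll(\log z)^2$. Since $\log(2n)\ll n^{1/\log z}\log z$, we also have
\[
\sum_{n\in\mathcal S}\frac{g(n)}{n}\big(\tau(n)\log(2n)\big)^{1/2}\ll(\log z)^{\sqrt2+1/2}.
\]
Our two bounds imply $\Delta^*(n)\ll(\tau(n)\log(2n))^{1/3}I(n)^{1/3}$. By H\"older's inequality, the sum in \eqref{eq:middle-reduced} is
\[
\ll(\log z)^{\frac23(\sqrt2+\frac12)+\frac23}=(\log z)^{1+2\sqrt2/3}.
\]
As $\frac9{10}(1-2\sqrt2/3)>0.0514$, each $j$ contributes $O(NM^{-1}L^{-0.0514})$. There are $O(L^{1/1000})$ values of $j$, and the proposition follows.
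\end{proof}

\subsection{The endgame}

Put
\[
\mathcal E(M)=\sum_{\substack{q\le Q_0\\ M\mid q}}E^*(q).
\]

\begin{prop}\label{prop:main}
For admissible $M$, we have
\[
\sum_nr(n)a(Mn)=\pi\gamma\,\mathfrak S(N)\frac NM+O\Big(\frac NML^{-1/20}+\mathcal E(M)\Big).
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:middle}, we need only consider $|j|>J$. The function $\psi_-(t)=\sum_{j<-J}\psi(t-j)$ has bounded variation, equals $1$ for $t\le-J-1$ and vanishes for $t\ge-J$. The terms with $j<-J$ and $j>J$ contribute $4\Sigma_-$ and $4\Sigma_+$ respectively, where
\begin{align*}
\Sigma_-&=\sum_u\chi(u)\sum_{Mu\mid m}a(m)\psi_-\Big(\log\frac{Mu^2}{m}\Big),\\
\Sigma_+&=\sum_v\sum_{Mv\mid m}\chi\Big(\frac m{Mv}\Big)a(m)\psi_-\Big(\log\frac{Mv^2}{m}\Big).
\end{align*}
In these sums $Mu$ and $Mv$ are at most $(MN)^{1/2}e^{-J/2}\le Q_0/4$.

In $\Sigma_+$, the variable $m$ lies in the classes $Mv$ and $3Mv$ modulo $4Mv$, and these carry opposite signs. Cubing permutes the odd residues modulo a power of $2$, so $\varrho(2^e,n)$ depends only on the parity of $n$. It follows that $\varrho(4Mv,Mv)=\varrho(4Mv,3Mv)$. The two main terms therefore cancel, and partial summation gives $\Sigma_+\ll\mathcal E(M)$.

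In the same way,
\[
\Sigma_-=\frac\gamma M\int_0^N\sum_u\frac{\chi(u)\varrho(Mu,0)}{u}\psi_-\Big(\log\frac{Mu^2}{y}\Big)dy+O(\mathcal E(M)).
\]
Since $\mathfrak s(\ell^e)=0$ for $\ell\mid M$ and $e\ge2$, we have
\[
\varrho(Mu,0)=\varrho(M,0)\sum_{\substack{d\mid u\\ (d,M)=1}}\mathfrak s(d).
\]
By \eqref{eq:rho-bounds} and the identity $L(1,\chi)=\pi/4$, for all $U>0$ we get
\[
\sum_{u\le U}\frac{\chi(u)\varrho(Mu,0)}{u}=\frac\pi4\varrho(M,0)\prod_{\ell\nmid M}\mathfrak S_\ell+O(U^{-1/3}).
\]
As $M$ is admissible, the main term here is $\frac\pi4\mathfrak S(N)+O(1/L)$. We use this with $U\asymp(y/M)^{1/2}e^{-J/2}$ and sum by parts. The result is $\Sigma_-=\frac\pi4\gamma\,\mathfrak S(N)N/M+O(N/(ML)+\mathcal E(M))$.
\end{proof}

Now take $M=1$. Proposition \ref{prop:BV} gives $\mathcal E(1)\ll N/L$, and Theorem \ref{T1} follows from \eqref{eq:R-a} and \eqref{eq:S-size}.

\section{Preliminaries on Gaussian integers}

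Let $\nu=\lceil3\log L\rceil$, and let $\pi_1,\dots,\pi_\nu$ be Gaussian primes whose norms are distinct primes congruent to $1$ modulo $4$. Put
\[
M=\prod_{j=1}^\nu|\pi_j|^2,\qquad \mathcal R=\Big\{\prod_{j=1}^\nu\mu_j:\ \mu_j\in\{\pi_j,\overline{\pi_j}\}\Big\}.
\]
The set $\mathcal R$ has $2^\nu$ elements, each of norm $M$. For distinct $\mu,\mu'\in\mathcal R$, let
\[
D(\mu,\mu')=\re(\mu\overline{\mu'})\im(\mu\overline{\mu'})=\tfrac12\im\big((\mu\overline{\mu'})^2\big).
\]
By unique factorization $(\mu\overline{\mu'})^2$ is not real, so $0<|D(\mu,\mu')|\le M^2$.

Regard $\re(\mu\zeta)$, $\im(\mu\zeta)$, $\re(\mu'\zeta)$ and $\im(\mu'\zeta)$ as linear forms in the two coordinates of $\zeta$. Up to sign, the determinant of any two of them is $M$, $\re(\mu\overline{\mu'})$ or $\im(\mu\overline{\mu'})$. They therefore define four distinct lines modulo every prime $\ell\nmid MD(\mu,\mu')$. We measure the effect of the other primes by
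\[
\mathcal D(\mu,\mu')=\prod_{\substack{\ell\mid D(\mu,\mu')\\ W<\ell\le L}}\Big(1+\frac3\ell\Big).
\]

\begin{lemma}\label{lem:choice}
Let $W\ge2$, and let $N$ be large in terms of $W$. The primes $\pi_j$ can be chosen so that $M$ is admissible and
\[
\mathcal E(M)\ll\frac N{ML},\qquad \E_{\mu\ne\mu'}\mathcal D(\mu,\mu')=1+O(W^{-1/2}),
\]
with absolute implied constants.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of Gaussian integers $a+bi$ with $a>b>0$ whose norm is a prime in $(\exp(L^{\eta/4}),\exp(L^{\eta/2})]$. Then $s:=\sum_{\varpi\in\mathcal P}|\varpi|^{-2}\asymp\log L$. Choose $\pi_1,\dots,\pi_\nu\in\mathcal P$ independently at random, giving $\varpi$ the probability $1/(s|\varpi|^2)$. They are distinct with probability $1-o(1)$, and in that event $M$ is admissible.

A given squarefree value of $M$ occurs with probability at most $\nu!/(s^\nu M)\le L^C/M$. By Proposition \ref{prop:BV}, the expectation of $M\mathcal E(M)$ over the event that the $\pi_j$ are distinct is
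\begin{equation}\label{eq:exp-E}
\le L^C\sum_{q\le Q_0}\tau(q)E^*(q)\ll N/L .
\end{equation}

Next, fix two different patterns of conjugation, defining $\mu$ and $\mu'$. Suppose that they differ at the index $j$, and condition on all $\pi_i$ with $i\ne j$. After interchanging $\mu$ and $\mu'$ if necessary, we have $\mu\overline{\mu'}=\beta\pi_j^2$, where $\beta$ is fixed and its norm has no prime factor up to $L$.

Let $d$ be a product of distinct primes in $(W,L]$. The binary quartic form $\im(\beta^2(a+bi)^4)$ is non-zero modulo each prime factor of $d$. So the condition $d\mid D(\mu,\mu')$ confines $\pi_j$ to at most $4^{\omega(d)}d$ classes modulo $d$. Suppose that $d\le T:=\exp((\log L)^2)$. For $X\ge\exp(L^{\eta/4})$, the Brun--Titchmarsh inequality in $\Z[i]$ (see \cite{Hux}) shows that a reduced class modulo $d$ contains $O(X/(\varphi(d)^2\log X))$ Gaussian primes of norm at most $X$. Hence $d$ divides $D(\mu,\mu')$ with probability $O(4^{\omega(d)}d/\varphi(d)^2)$.

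We expand the product $\mathcal D$ and use Rankin's trick for $d>T$. The expectation of $\mathcal D(\mu,\mu')-1$ is then
\begin{equation}\label{eq:exp-D}
\ll\sum_{d>W}\frac{12^{\omega(d)}}{\varphi(d)^2}+T^{-1/\log L}\prod_{\ell\le L}\Big(1+\frac{3e}{\ell}\Big)\ll W^{-1/2}.
\end{equation}
Average this over the pairs of patterns. The quantities in \eqref{eq:exp-E} and \eqref{eq:exp-D} are non-negative, so Markov's inequality provides a choice with all the required properties.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $0<\kappa\le\delta/2$ and the integer $W\ge W_0$ be constants, to be chosen at the end, and put
\[
\ee_0=e^{-\delta/(2\kappa)}+W^{-1/2}.
\]
We assume that $N$ is large in terms of $\kappa$ and $W$. The implied constants in this section depend on neither. Choose $M$ and $\mathcal R$ by Lemma \ref{lem:choice}, and consider the equation
\begin{equation}\label{eq:M-eq}
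M|\zeta|^2+x_1^3+x_2^3+x_3^3=N,\qquad \zeta=u_1+iu_2\in\Z[i].
\end{equation}
We use the notation of Section 3 with $B=M(u_1^2+u_2^2)$. Let $w_0$ equal $1$ for $H^{-1/2}\le|\bu|\le1$ and be supported in $H^{-1/2}/2\le|\bu|\le2$. By \eqref{eq:J}, we have $\mathfrak J\ll1/M$.

For a function $\phi$ on $\Z[i]$, let $\langle\phi\rangle$ be the sum of $\phi(\zeta)w_N(\by)$ over the solutions of \eqref{eq:M-eq} in which $x_1x_2x_3$ has no prime factor less than $N^\kappa$. For $\mu\in\mathcal R$, let $\Theta_\mu(\zeta)=1$ if the integer $\re(\mu\zeta)\im(\mu\zeta)$ is divisible by no $\ell^W$ with $\ell\le W$ and by no prime in $(W,N^\kappa)$. Let $\Theta_\mu(\zeta)=0$ otherwise.

\subsection{Estimation of the variance}

Proposition \ref{prop:sieve} applies to each of $\langle1\rangle$, $\langle\Theta_\mu\rangle$ and $\langle\Theta_\mu\Theta_{\mu'}\rangle$. Denote the local factors for $\langle1\rangle$ by $\sigma_\ell^{0}$. For $\ell\nmid M$, inserting \eqref{eq:rho} into \eqref{eq:sigma} and evaluating the Gauss sums gives $\sigma_\ell^0=(1-1/\ell)^3\mathfrak S_\ell$. For $\ell\mid M$ we have $\sigma_\ell^0=1+O(\ell^{-1/2})$. By \eqref{eq:S-size}, it follows that $\sigma_\ell^0\gg1$ and
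\begin{equation}\label{eq:X}
X:=N\mathfrak J\prod_{\ell<N^\kappa}\sigma_\ell^0\ll\frac{N}{\kappa^3ML^3}.
\end{equation}

Now insert $\Theta_\mu$, or $\Theta_\mu\Theta_{\mu'}$ with $\mu\ne\mu'$. We compare the new local factor $\sigma_\ell$ with $\sigma_\ell^0$ in three cases.

If $\ell\le W$, multiplication by $\mu$ preserves the measure on $\Z_\ell[i]$. So the set removed from $\Z_\ell^2$ has measure $O(\ell^{-W/2})$, and \eqref{eq:sigma} gives $\sigma_\ell/\sigma_\ell^0=1+O(\ell^{-W/2})$.

If $\ell\mid M$, the linear forms are non-zero modulo $\ell$, because $\ell$ divides no element of $\mathcal R$. Thus $\sigma_\ell/\sigma_\ell^0=1+O(1/\ell)$, and these primes contribute $1+o(1)$ in total.

If $\ell$ is good, then $\sigma_\ell/\sigma_\ell^0=(1-1/\ell)^{t_\ell}(1+O(\ell^{-3/2}))$. For $\Theta_\mu$ we have $t_\ell=2$. For $\Theta_\mu\Theta_{\mu'}$ we have $t_\ell\ge2$, with $t_\ell=4$ unless $\ell\mid D(\mu,\mu')$. There are $O(L^\eta)$ primes dividing $D(\mu,\mu')$, so those exceeding $L$ change the product by a factor $1+o(1)$.

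Put $V=\prod_{W<\ell<N^\kappa}(1-1/\ell)^2\gg L^{-2}$. We conclude that
\begin{align*}
\langle1\rangle&=X(1+O(\ee_0))+O(N^{1-4\delta}),\\
\langle\Theta_\mu\rangle&=XV(1+O(\ee_0))+O(N^{1-4\delta}),\\
\langle\Theta_\mu\Theta_{\mu'}\rangle&\le XV^2\mathcal D(\mu,\mu')(1+O(\ee_0))+O(N^{1-4\delta})\qquad(\mu\ne\mu').
\end{align*}
Let $\Xi=V^{-1}\E_{\mu\in\mathcal R}\Theta_\mu$. In $\langle\Xi^2\rangle$ the terms with $\mu=\mu'$ have relative size $O(2^{-\nu}/V)$, which is $o(1)$ because $3\log2>2$. Expanding the square and using Lemma \ref{lem:choice} and \eqref{eq:X}, we obtain
\begin{equation}\label{eq:variance}
\langle(\Xi-1)^2\rangle\ll\ee_0X+N^{1-3\delta}\ll\frac{\ee_0}{\kappa^3}\cdot\frac N{ML^3}.
\end{equation}

\subsection{Completion of the proof}

By Proposition \ref{prop:main}, Lemma \ref{lem:choice} and \eqref{eq:S-size}, we have $\sum_nr(n)a(Mn)\gg N/M$. By Lemma \ref{lem:crude}, the terms with $n\le N/H$ contribute only $O(N^{1-\delta/2})$. Hence there is an absolute constant $c_0>0$ such that \eqref{eq:M-eq} has at least $c_0N/(ML^3)$ solutions in which $|\zeta|^2>N/H$ and each $x_i$ is a prime $p_i>N^{3/10}$. Each of these solutions is counted in $\langle\,\cdot\,\rangle$ with $w_N(\by)=1$.

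We choose $\kappa$ small, and then $W$ large, so that the bound in \eqref{eq:variance} is less than $c_0N/(ML^3)$. This is possible because $\kappa^{-3}e^{-\delta/(2\kappa)}\to0$ as $\kappa\to0$. Then $\Xi$ cannot vanish at all of these solutions. Take a solution with $\Xi(\zeta)>0$ and an element $\mu\in\mathcal R$ with $\Theta_\mu(\zeta)=1$, and put
\[
x=|\re(\mu\zeta)|,\qquad y=|\im(\mu\zeta)|.
\]
Then $x^2+y^2=M|\zeta|^2$, so that $N=x^2+y^2+p_1^3+p_2^3+p_3^3$. The product $xy$ is non-zero, since it is not divisible by $2^W$, and it is at most $N$. By the definition of $\Theta_\mu$, we have $\Omega(xy)\le W^2+1/\kappa$. This proves Theorem \ref{T2}.

\end{document}
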